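\documentclass[10pt,oneside]{amsart}
\usepackage[a4paper,textheight=25cm,textwidth=16cm,centering]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{coro}[thm]{Corollary}
\newtheorem{lemm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Roman{thmintro}}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem*{question}{Question}
\theoremstyle{remark}
\newtheorem{constr}[thm]{Construction}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\Cn}{\mathcal{C}}
\newcommand{\Pp}{\mathcal{P}}
\newcommand{\aaa}{\mathfrak{a}}
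\newcommand{\bbb}{\mathfrak{b}}
\newcommand{\eb}{\bar e}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Fin}{\mathrm{Fin}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\orb}{/\!/}
\newcommand{\onto}{\twoheadrightarrow}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Surj}{Surj}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\thick}{thick}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\Circ}{Circ}
\DeclareMathOperator*{\colim}{colim}

\title{Thick Ideals in Global Homotopy Theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study which compact global spectra can be built from a given one. For families of finite nilpotent groups we show that, at every finite chromatic height, this is decided by the Morava $K$-theory of the geometric fixed points, and that all prime ideals of finite height come from pronilpotent groups. Rationally we determine the whole Balmer spectrum. We also show that the restriction to nilpotent groups is sharp. If a family closed under products contains one non-nilpotent group, then some prime ideals come from no profinite group, and membership in thick ideals is undecidable.
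\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Hopkins and Smith \cite{HS} showed that the Morava $K$-theories decide whether one finite spectrum can be built from another using cofiber sequences and retracts. The same question can be asked in any tensor triangulated category, where one also allows tensoring with an arbitrary object. A class of objects closed under these operations is a \emph{thick ideal}. Thick ideals of compact objects index finite localizations, and Balmer's spectrum of prime ideals \cite{Balmer} organizes them into a space.

For a single compact Lie group $G$ the answer has the same shape as for spectra. Thick ideals of finite $G$-spectra are determined by the Morava $K$-theories of the geometric fixed points. This is due to Balmer and Sanders \cite{BS} for finite groups, building on work of Strickland, and to Barthel, Greenlees and Hausmann \cite{BGH} in general.

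Global homotopy theory, as developed by Schwede \cite{Schwede}, studies objects on which all the groups of some family act compatibly. Many of its theorems reduce a global statement to a separate statement for each group. Our starting point is Barrero's work on operads in orthogonal spaces \cite{Barrero}, which gives a strong instance of this principle. He shows that a morphism between arbitrary operads induces a Quillen equivalence on algebras exactly when it is an equivalence on suitable fixed points for every group. A main ingredient is that the box product can be computed, up to global equivalence, one group at a time. We ask whether the same principle governs what can be built with this product after stabilization.

\begin{question}
Do the geometric fixed points decide whether one compact global spectrum lies in the thick ideal generated by another?
\end{question}

The methods used for a single group do not apply, because compact global spectra are rarely dualizable. The rational form of the question was taken up by Barrero, Barthel, Pol, Strickland and Williamson \cite{BBPSW1,BBPSW2}, building on \cite{PS}. They compute the rational Balmer spectrum for several infinite families, including the elementary abelian $p$-groups, the cyclic groups and the abelian $p$-groups of bounded rank. They also show that it has infinite Krull dimension for the family of all finite abelian $p$-groups. We know of no earlier answer for all finite $p$-groups, for all finite groups, or at positive chromatic height.

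Call a family of groups \emph{multiplicative} if it is closed under subgroups, quotients and finite products. Our first main result answers the question positively for nilpotent groups at all finite heights.

\begin{thmintro}[Theorem~\ref{thm:main}]\label{intro1}
Let $\U$ be a multiplicative family of finite nilpotent groups, let $p$ be a prime and let $0\leqslant n<\infty$. For compact $\U$-global spectra $X$ and $Y$ the following are equivalent.
\begin{enumerate}[i)]
\item $X$ lies in the thick ideal generated by $Y$ and the $K(n)$-acyclic finite spectra.
\item For all $G\in\U$ and $0\leqslant m\leqslant n$, if $K(m)_*\Phi^GY=0$ then $K(m)_*\Phi^GX=0$.
\end{enumerate}
\end{thmintro}

Condition i) says that $X$ can be built from $Y$ after $L_n^f$-localization. For $n=0$ the theorem classifies the finitely generated thick ideals of compact rational global spectra.

Finite groups do not account for all prime ideals. For a pro-$\U$ group $\Gamma$, let $\Phi^\Gamma X$ be the colimit of the spectra $\Phi^{\Gamma/N}X$ along the inflation maps. The compact $X$ with $K(n)_*\Phi^\Gamma X=0$ form a prime ideal $P(\Gamma,p,n)$. In general, a prime ideal has \emph{height $n$ at $p$} if the finite spectra that it contains are exactly the $K(n)$-acyclic ones.

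\begin{thmintro}[Theorems~\ref{thm:primes} and~\ref{thm:rational}]\label{intro2}
Let $\U$ be a multiplicative family of finite nilpotent groups. Every prime ideal of compact $\U$-global spectra of finite height $n$ at $p$ has the form $P(\Gamma,p,n)$. Two pro-$\U$ groups give the same prime if and only if they have the same finite quotients.

At height zero, the prime of $\Gamma$ is contained in that of $\Gamma'$ if and only if every finite quotient of $\Gamma'$ is a quotient of $\Gamma$, and the two groups have the same finite $\ell$-group quotients whenever the Sylow $\ell$-subgroup of $\Gamma$ is topologically finitely generated.
\end{thmintro}

From this we obtain the rational Balmer spectrum with its topology, and all rational thick ideals. Our last main result shows that nilpotence is exactly the right hypothesis.

\begin{thmintro}[Theorem~\ref{thm:wild}]\label{intro3}
Let $\U$ be a multiplicative family of finite groups which contains a non-nilpotent group.
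\begin{enumerate}[i)]
\item There is a compact rational $\U$-global spectrum $Y$ which generates a proper thick ideal, although $\Phi^\Gamma Y\neq0$ for every pro-$\U$ group $\Gamma$, finite or not.
\item No algorithm decides whether a given compact rational $\U$-global spectrum generates the unit ideal. No algorithm decides whether its geometric fixed points vanish at some $G\in\U$.
\end{enumerate}
\end{thmintro}

So for a multiplicative family of finite groups, each of Theorems~\ref{intro1} and~\ref{intro2} holds if and only if all its groups are nilpotent. They fail already for the family generated by $\Sigma_3$. The answer to the question is also negative for integral global spectra on all compact Lie groups (Corollary~\ref{cor:lie}).

The dividing line comes from the center. A surjection onto a nilpotent group can be multiplied by a homomorphism into the center. When the source has many generators there are many such twists, and an alternating sum of them shows that a top cell of a compact object cannot cancel. Surjections onto a group with trivial center admit no such twists, and we use them to encode arbitrary first order structures.

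The use of profinite groups as points and the filtration by the order of the groups come from \cite{PS,BBPSW1,BBPSW2}. The survival of top cells is close in spirit to the growth theorems of \cite{BBPSW1}. Encoding structures in groups is a classical method in model theory, see for example \cite{Zamyatin,Mekler}. We leave two problems open. We do not classify the primes of height $\infty$, and we do not determine the inclusions between primes when positive heights are involved.

\subsection{Structure of this paper}

Section~\ref{sec:background} recalls what we need from chromatic and global homotopy theory. At each height it replaces global spectra by functors on groups and surjections. Section~\ref{sec:cells} studies the cells of such functors and contains the twisting argument. We prove Theorems~\ref{intro1} and~\ref{intro2} in Section~\ref{sec:nilpotent}, and Theorem~\ref{intro3} in Section~\ref{sec:wild}. The passage from global spectra to functors is justified in Appendix~\ref{app}.

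\subsection{Notation and conventions}

Groups are finite unless we say otherwise. A \emph{family} is a non-empty class of groups closed under isomorphisms, subgroups and quotients, and $\Fin$ is the family of all finite groups. We write $H\onto G$ if there is a surjective homomorphism from $H$ to $G$. A \emph{subdirect product} of $G$ and $H$ is a subgroup of $G\times H$ that surjects onto both factors. A \emph{pro-$\U$ group} is a profinite group whose finite continuous quotients lie in $\U$.

We write $\otimes$ for all smash products, and $K(0)=H\QQ$. The thick and the localizing subcategory generated by a class of objects are denoted by $\thick(-)$ and $\Loc(-)$. We use two results of Neeman \cite{Neeman} about a set $\mathcal S$ of compact objects in a compactly generated stable $\infty$-category.
\begin{enumerate}[label=(N\arabic*)]
\item A compact object of $\Loc(\mathcal S)$ lies in $\thick(\mathcal S)$.
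\item If $Z$ is compact in the localization away from $\mathcal S$, then $Z\oplus\Sigma Z$ is the localization of a compact object.
\end{enumerate}

\section{Background}\label{sec:background}

\subsection{Chromatic localizations}

Fix a prime $p$. For $0\leqslant n<\infty$ let $\Cn_n$ be the category of $K(n)$-acyclic finite spectra, and let $L_n^f$ be the finite localization away from $\Cn_n$ \cite{Miller}. Thus $L_0^f$ is rationalization, and each $L_n^f$ includes localization at $p$. Let $F_0=\Sph$, and for $n\geqslant1$ choose a $p$-torsion finite spectrum $F_n$ of type $n$. Put $T_n=L_n^fF_n$. We use the following standard facts.
\begin{enumerate}[label=(C\arabic*)]
\item $L_n^f$ is given by tensoring with $L_n^f\Sph$. The fiber of $\Sph\to L_n^f\Sph$ lies in $\Loc(\Cn_n)$, and $L_n^f\Sph$ lies in $\Loc(T_0,\dots,T_n)$.
\item If $0\neq V\in\thick(T_n)$, then $K(n)_*V\neq0$ and $\thick(V)=\thick(T_n)$.
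\item Let $V$ be an $L_n^f$-local spectrum with an action of a finite group $\Lambda$, and let $F$ be a finite spectrum of type $n$. Then the norm map $(V\otimes F)_{h\Lambda}\to(V\otimes F)^{h\Lambda}$ is an equivalence.
\end{enumerate}
Fact (C2) follows from (N2) and the thick subcategory theorem \cite{HS}. Fact (C3) is a form of Kuhn's Tate vanishing theorem \cite{Kuhn}.

By (C3), the spectrum $T_n$ with the trivial $\Lambda$-action is compact among $L_n^f$-local spectra with $\Lambda$-action. By (N1) it lies in $\thick(\Lambda_+\otimes T_n)$. Hence for any object $Z$ with a $\Lambda$-action in a presentable stable $\infty$-category,
\begin{equation}\label{eq:orbits}
Z_{h\Lambda}\otimes T_n\in\thick(Z\otimes T_n).
\end{equation}

\subsection{Global spectra and functors on surjections}

For a multiplicative family $\U$ let $\Sp_\U$ be the $\infty$-category of $\U$-global spectra \cite[Chapter~4]{Schwede}. It is compactly generated by the suspension spectra $b_G=\Sigma^\infty_+B_{\mathrm{gl}}G$ for $G\in\U$. Here the global classifying space $B_{\mathrm{gl}}G$ is the semifree orthogonal space $L_{G,V}$ of a faithful representation $V$. Since $b_G\otimes b_H\simeq b_{G\times H}$, the compact objects form a tensor triangulated category.

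For any family $\U$ let $\E$ be the $(2,1)$-category whose objects are the groups in $\U$, with mapping groupoids $\E(H,G)=\Surj(H,G)\orb G$. Each component of $\E(H,G)$ is a classifying space of the center of $G$. We give $\Fun(\E^\op,\Sp)$ the pointwise tensor product, and put
\[e_G=\Sigma^\infty_+\E(-,G),\qquad \K_n=\K_n(\U)=\thick(e_G\otimes T_n\mid G\in\U).\]
Thus $\map(e_G,X)\simeq X(G)$, and the objects of $\K_n$ are compact among $L_n^f$-local functors. For a pro-$\U$ group $\Gamma$ we set $X(\Gamma)=\colim_NX(\Gamma/N)$, where $N$ runs over the open normal subgroups.

\begin{prop}\label{prop:compare}
Let $\U$ be a multiplicative family. Geometric fixed points and inflations define a symmetric monoidal functor
\[\Phi\colon\Sp_\U\to\Fun(\E^\op,\Sp)\]
which preserves colimits, and each $e_G$ is in its image. It restricts to an equivalence from $\Loc(b_G\otimes T_n\mid G\in\U)$ to $\Loc(e_G\otimes T_n\mid G\in\U)$, and hence from $\thick(b_G\otimes T_n\mid G\in\U)$ to $\K_n$.
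\end{prop}

The proof is in Appendix~\ref{app}. For $n=0$ this is the algebraic model of Schwede \cite[Section~4.5]{Schwede} and Wimmer \cite{Wimmer}. Indeed, the components of the mapping spaces of $\E$ are rationally acyclic, so rationally $\E$ can be replaced by its homotopy category $h\E$. Then $\K_0$ consists of the bounded complexes of finitely generated projective functors from $h\E^\op$ to $\QQ$-vector spaces.

\section{Cells of compact functors}\label{sec:cells}

In this section $\U$ is any family. We fix $p$ and $n$, and abbreviate $T=T_n$, $\K=\K_n$ and $\eb_G=e_G\otimes T$.

\begin{lemm}\label{lem:basic}
Let $G,H\in\U$ and $X\in\K$.
\begin{enumerate}[i)]
\item $e_G\otimes\eb_H$ lies in the thick subcategory generated by the $\eb_W$, where $W\in\U$ is a subdirect product of $G$ and $H$.
\item If $H\onto G$, then $e_H$ is a retract of $e_H\otimes e_G$.
\item $X(H)$ lies in $\thick(T)$.
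\end{enumerate}
\end{lemm}
\begin{proof}
Let $M$ be any group. Sorting homomorphisms by the conjugacy class of their image gives a decomposition of functors on $\E^\op$
\begin{equation}\label{eq:image}
\Sigma^\infty_+\big(\Hom(-,M)\orb M\big)\simeq\bigoplus_{(W\leqslant M),\ W\in\U}(e_W)_{h(N_MW/W)}.
\end{equation}
For $M=G\times H$, the summands indexed by the subdirect products add up to $e_G\otimes e_H$. So i) follows from \eqref{eq:orbits}. For ii), use the graph of a surjection and the projection to the first factor. For iii) we may assume $X=\eb_G$. Then $X(H)$ is a finite sum of homotopy orbits of $T$, and \eqref{eq:orbits} applies again.
\end{proof}

An \emph{ideal} of $\K$ is a thick subcategory closed under tensoring with every $e_G$. For $n=0$ these are the usual thick ideals. We write $\langle\mathcal S\rangle$ for the ideal generated by $\mathcal S$, and
\[\supp X=\{H\in\U\mid X(H)\neq0\}.\]
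By Lemma~\ref{lem:basic}~iii) and (C2), $H\in\supp X$ if and only if $K(n)_*X(H)\neq0$. The objects that vanish at a given group form an ideal.

Let $\aaa\subseteq\U$ be a class closed under quotients. Write $X_\aaa\to X$ for the counit from the left Kan extension of the restriction of $X$ to $\aaa$. It is an equivalence at all groups in $\aaa$. We have $(e_G)_\aaa=e_G$ if $G\in\aaa$, and $(e_G)_\aaa=0$ otherwise. Hence if $X\in\thick(\eb_G\mid G\in\mathcal S)$, then
\begin{equation}\label{eq:truncate}
X_\aaa\in\thick(\eb_G\mid G\in\mathcal S\cap\aaa),\qquad X/X_\aaa\in\thick(\eb_G\mid G\in\mathcal S\setminus\aaa).
\end{equation}

Taking for $\aaa$ the groups of order at most $k$ gives a finite filtration $X_{\leqslant k}$ of each $X\in\K$. Put $\gr_kX=X_{\leqslant k}/X_{\leqslant k-1}$ and $\partial_GX=(\gr_{|G|}X)(G)$. The functor $\gr_kX$ is left Kan extended from the groupoid of groups of order $k$. The surjections from $H$ to such groups are classified by their kernels, so
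\begin{equation}\label{eq:layer}
(\gr_kX)(H)\simeq\bigoplus_{N\trianglelefteq H,\ [H:N]=k}\partial_{H/N}X.
\end{equation}
Inflation along a surjection maps the summand of $N$ by an equivalence to the summand of the preimage of $N$.

\begin{defi}
A group $G$ is a \emph{cell} of $X\in\K$ if $\partial_GX\neq0$.
\end{defi}

If $X\in\thick(\eb_G\mid G\in\mathcal S)$, then every cell of $X$ is isomorphic to a group in $\mathcal S$. So $X$ has finitely many cells up to isomorphism, and it has at least one unless $X=0$. The next result is the main step towards Theorems~\ref{intro1} and~\ref{intro2}.

\begin{prop}\label{prop:key}
Let $G$ be a cell of maximal order of $X\in\K$, and let $C_1,\dots,C_s$ be non-trivial central subgroups of $G$. Assume that each normal subgroup $N\neq1$ for which $G/N$ is a cell of $X$ contains some $C_i$. If $H\in\U$ surjects onto $G\times C_1\times\dots\times C_s$, then $\eb_H\in\langle X\rangle$. In particular $X(H)\neq0$.
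\end{prop}
\begin{proof}
By Lemma~\ref{lem:basic}~ii) we may assume that $H=G\times C$, where $C=C_1\times\dots\times C_s$. Put $k=|G|$ and $V=\partial_GX$. Since $X\simeq X_{\leqslant k}$ there is a map $X\to\gr_kX$. Evaluating it at $H$ and projecting to the summand of $1\times C$ in \eqref{eq:layer} gives a map $\pi\colon X(H)\to V$.

We first show that $\pi$ has a section. For $J\subseteq\{1,\dots,s\}$ let $C_J\leqslant G$ be generated by the $C_i$ with $i\in J$, and define a surjective homomorphism
\[\alpha_J\colon H\to G,\qquad (g,c_1,\dots,c_s)\mapsto g\prod_{i\in J}c_i.\]
Let $\mathcal J$ be the category $a\rightrightarrows b\to c$ in which the two composites agree. There is a functor from $\mathcal J^s$ to groups and surjections which sends $(x_1,\dots,x_s)$ to
\[G/C_{\{i\mid x_i=c\}}\times\prod_{x_i=a}C_i.\]
In the $i$th coordinate, the two arrows $a\rightrightarrows b$ forget the factor $C_i$ or multiply it into the first factor, and $b\to c$ is the quotient map. These maps commute strictly because the $C_i$ are central.

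A diagram $P(c)\to P(b)\rightrightarrows P(a)$ indexed by $\mathcal J^\op$ in a stable $\infty$-category gives a map from $P(c)$ to the equalizer. So it gives a natural map $P(b)/P(c)\to P(a)$ whose restriction to $P(b)$ is the difference of the two arrows. Apply this in each of the $s$ coordinates. Write $t(Z)$ for the total cofiber of the cube $J\mapsto Z(G/C_J)$. We obtain a map
\[\delta\colon t(Z)\to Z(H),\]
natural in the functor $Z$, whose restriction to $Z(G)$ is $\sum_J(-1)^{|J|}\alpha_J^*$.

We claim that $t(\gr_jX)=0$ for $j<k$. By \eqref{eq:layer} the cube in question is a sum over the normal subgroups $N$ of index $j$ in $G$. The summand of $N$ has the value $\partial_{G/N}X$ at those $J$ with $C_J\leqslant N$, and is zero at the others. If $N$ contains some $C_i$, this cube is constant in the $i$th direction, so its total cofiber vanishes. Otherwise $\partial_{G/N}X=0$ by assumption. This proves the claim, and so $t(X)\to t(\gr_kX)$ is an equivalence.

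The functor $\gr_kX$ vanishes on proper quotients of $G$, so $t(\gr_kX)\simeq V$. On it, $\delta$ is the alternating sum of the maps $\alpha_J^*$, and $\alpha_J^*$ lands in the summand of $\ker\alpha_J$. This kernel equals $1\times C$ only for $J=\emptyset$. By naturality, $\pi\circ\delta\colon t(X)\to V$ is an equivalence. Thus $\pi$ has a section $\sigma$.

Now let $q\colon\E_{/H}\to\E$ be the projection. As $H$ is terminal in the slice, $\sigma$ determines a map from the constant functor $V$ to $q^*X$. For each object $H'\to H$ of the slice, the indexing set in \eqref{eq:layer} has a distinguished element, the preimage of $1\times C$. Inflations are injective on the indexing sets, so they preserve both this element and its complement. Hence the distinguished summands split off from $q^*\gr_kX$ as a functor, and this functor is constant with value $V$. The resulting composite
\[V\to q^*X\to q^*\gr_kX\to V\]
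of functors on the slice is $\pi\circ\sigma$ at the terminal object, so it is an equivalence.

Left Kan extension along $q$ satisfies $q_!q^*Z\simeq Z\otimes e_H$. Therefore $V\otimes e_H$ is a retract of $X\otimes e_H$. Finally $T\in\thick(V)$ by Lemma~\ref{lem:basic}~iii) and (C2), so $\eb_H\in\langle X\rangle$.
\end{proof}

The following lemma makes up for the lack of duals.

\begin{lemm}\label{lem:cech}
Let $I$ be an ideal of $\K$. If $X\in\langle I,\eb_G\rangle$, then $X\in\langle I,X\otimes e_G\rangle$.
\end{lemm}
\begin{proof}
Let $u$ be the realization of the \v{C}ech nerve $e_G^{\otimes(\bullet+1)}$, and let $c$ be the cofiber of $u\to\Sph$. Then $c$ vanishes at all groups that surject onto $G$, so $c\otimes e_G=0$. The subcategory $\Loc(I)$ is closed under tensoring with arbitrary functors, because the $e_H$ generate them. So the objects $Z\in\K$ with $Z\otimes c\in\Loc(I)$ form an ideal containing $I$ and $\eb_G$, and therefore $X$. Also $X\otimes u\in\Loc\langle X\otimes e_G\rangle$. Hence $X\in\Loc\langle I,X\otimes e_G\rangle$, and (N1) gives the result.
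\end{proof}

\section{Main results for nilpotent groups}\label{sec:nilpotent}

In this section $\U$ is a family of nilpotent groups. It need not be multiplicative unless we say so.

\subsection{The ideals of \texorpdfstring{$\K_n$}{Kn}}

We keep the notation of Section~\ref{sec:cells}, and write $d_\ell(G)=\dim\Hom(G,\FF_\ell)$ for a prime $\ell$.

\begin{lemm}\label{lem:surj}
Let $H\onto G$, and let $C$ be a product of groups of prime order. If $d_\ell(H)\geqslant d_\ell(G)+d_\ell(C)$ for all $\ell$, then $H\onto G\times C$.
\end{lemm}
\begin{proof}
Fix a surjection $\alpha\colon H\to G$. Choose $\phi\colon H\to C$ so that, for each $\ell$, its components of order $\ell$ are linearly independent modulo $\alpha^*\Hom(G,\FF_\ell)$. The image of $(\alpha,\phi)$ is a subdirect product of $G$ and $C$. If it were proper, Goursat's lemma would give a non-zero homomorphism $H\to\FF_\ell$ that factors through both $\alpha$ and $\phi$, a contradiction.
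\end{proof}

\begin{defi}
An \emph{age} is a non-empty class $\aaa\subseteq\U$ which is closed under quotients, and in which any two groups are quotients of a third. We write $\Pi(\aaa)$ for the set of primes $\ell$ such that $d_\ell$ is unbounded on $\aaa$, and put $N_\aaa=\langle\eb_G\mid G\notin\aaa\rangle$.
\end{defi}

The finite quotients of a pro-$\U$ group form an age. Every age arises in this way, since it is countable up to isomorphism and we can take the limit of a cofinal tower. Note that the objects of $N_\aaa$ vanish at all groups in $\aaa$.

\begin{prop}\label{prop:dichotomy}
Let $\aaa$ be an age and $X\in\K$. Exactly one of the following holds.
\begin{enumerate}[a)]
\item There is $Q\in\aaa$, of order prime to $\Pi(\aaa)$, with $X\otimes e_Q\in N_\aaa$.
\item There is $H\in\aaa$ with $\eb_H\in\langle X,N_\aaa\rangle$.
\end{enumerate}
In case a), $X$ vanishes at all groups in $\aaa$ that surject onto $Q$. In case b), it is non-zero at all groups in $\aaa$ that surject onto $H$.
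\end{prop}
\begin{proof}
The last two claims follow by evaluating at the groups in question. They show that the two cases exclude each other, as some group in $\aaa$ surjects onto both $Q$ and $H$.

Write $\Pi=\Pi(\aaa)$. For integers $c,m\geqslant1$ let $\V$ be the family of nilpotent groups of class at most $c$ and exponent dividing $m$. Choose $c$ and $m$ so that $X\in\thick(\eb_G\mid G\in\V\cap\U)$. The family $\V$ is multiplicative, and it contains only finitely many groups with a given number of generators.

The groups in $\aaa\cap\V$ of order prime to $\Pi$ have a bounded number of generators, so there are finitely many of them. Any two are quotients of a third, namely the image in their product of a group in $\aaa$ that surjects onto both. So they are all quotients of one of them, which we call $Q$.

Let $X'=(X\otimes e_Q)_\aaa$. By \eqref{eq:truncate} it agrees with $X\otimes e_Q$ modulo $N_\aaa$. If $X'=0$ we are in case a), so assume $X'\neq0$. By Lemma~\ref{lem:basic}~i) and \eqref{eq:truncate}, each cell of $X'$ lies in $\aaa\cap\V$ and surjects onto $Q$. A nilpotent group is the product of its Sylow subgroups. By the maximality of $Q$, each cell is therefore the product of a $\Pi$-group and a copy of $Q$.

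Let $G$ be a cell of $X'$ of maximal order, and let $C_1,\dots,C_s$ be its central subgroups whose order is a prime in $\Pi$. If $N\neq1$ and $G/N$ is a cell, then $N$ is a $\Pi$-group. A non-trivial normal subgroup of a nilpotent group meets the center non-trivially, so $N$ contains some $C_i$. The age $\aaa$ contains groups $H\onto G$ for which $d_\ell(H)$ is as large as we like for all $\ell\in\Pi$ dividing $|G|$. By Lemma~\ref{lem:surj} one of them surjects onto $G\times C_1\times\dots\times C_s$. Proposition~\ref{prop:key} gives $\eb_H\in\langle X'\rangle\subseteq\langle X,N_\aaa\rangle$, which is case b).
\end{proof}

\begin{thm}\label{thm:layer}
For $X,Y\in\K$ we have $X\in\langle Y\rangle$ if and only if $\supp X\subseteq\supp Y$.
\end{thm}
\begin{proof}
The condition is clearly necessary. Assume that $X\notin\langle Y\rangle$. By Zorn's lemma there is an ideal $I$ which is maximal among those that contain $Y$ but not $X$. Let
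\[\aaa=\{G\in\U\mid\eb_G\notin I\}.\]
This class is non-empty since $I$ is proper, and it is closed under quotients by Lemma~\ref{lem:basic}~ii).

For $G\in\aaa$, maximality gives $X\in\langle I,\eb_G\rangle$. So $X\in\langle I,X\otimes e_G\rangle$ by Lemma~\ref{lem:cech}, and in particular $X\otimes e_G\notin I$. If also $H\in\aaa$, we can tensor the same relation for $H$ with $e_G$, and we get $X\in\langle I,X\otimes e_G\otimes e_H\rangle$. Thus $X\otimes e_G\otimes e_H\notin I$. This object lies in $\langle e_G\otimes\eb_H\rangle$, so by Lemma~\ref{lem:basic}~i) some subdirect product of $G$ and $H$ lies in $\aaa$. Hence $\aaa$ is an age, and $N_\aaa\subseteq I$.

Now apply Proposition~\ref{prop:dichotomy}. The object $Y$ is not in case b), because $Y\in I$. The object $X$ is not in case a), because $X\otimes e_Q\notin I$ for all $Q\in\aaa$. So some group in $\aaa$ lies in $\supp X$ but not in $\supp Y$.
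\end{proof}

By Lemma~\ref{lem:basic}~i), $\K$ is closed under tensor products. A proper ideal $I$ is \emph{prime} if $X\otimes Y\in I$ implies that $X\in I$ or $Y\in I$.

\begin{prop}\label{prop:primes}
The assignment $I\mapsto\{G\mid\eb_G\notin I\}$ is a bijection from prime ideals of $\K$ to ages. The prime $I_\aaa$ of an age $\aaa$ consists of the objects in case a) of Proposition~\ref{prop:dichotomy}. If $\aaa$ is the age of a pro-$\U$ group $\Gamma$, then $I_\aaa=\{X\mid K(n)_*X(\Gamma)=0\}$.
\end{prop}
\begin{proof}
Let $I$ be prime. Then $\aaa=\{G\mid\eb_G\notin I\}$ is an age by Lemma~\ref{lem:basic}, and $N_\aaa\subseteq I$. If $X$ is in case a), then $X\otimes\eb_Q\simeq X\otimes e_Q\otimes F_n$ lies in $I$, so $X\in I$. If $X$ is in case b), then $X\notin I$. So $I$ is determined by $\aaa$.

For a pro-$\U$ group $\Gamma$, the objects with $K(n)_*X(\Gamma)=0$ form a prime by the K\"unneth theorem. The spectrum $e_G(\Gamma)$ is the suspension spectrum of a space which is non-empty exactly when $G$ is a quotient of $\Gamma$. So the age of this prime is the age of $\Gamma$.
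\end{proof}

\subsection{The ideals of compact global spectra}

For a thick ideal of compact objects of $\Sp_\U$, the localizing subcategory $L$ that it generates is closed under tensoring with all global spectra. By Proposition~\ref{prop:compare}, the objects of $\K_m$ that correspond to objects of $L$ therefore form an ideal. We denote it by $L_{[m]}$.

\begin{thm}[Theorem~\ref{intro1}]\label{thm:main}
Let $\U$ be a multiplicative family of nilpotent groups, and let $X,Y\in\Sp_\U$ be compact. Then $X$ lies in the thick ideal generated by $Y$ and $\Cn_n$ if and only if, for all $G\in\U$ and $m\leqslant n$, $K(m)_*\Phi^GY=0$ implies $K(m)_*\Phi^GX=0$.
\end{thm}
\begin{proof}
The spectra in $\Cn_n$ are $K(m)$-acyclic for all $m\leqslant n$, so the condition is necessary. Assume that it holds, and let $L$ be the localizing subcategory generated by the thick ideal in the statement.

Let $m\leqslant n$. The support of $\Phi X\otimes T_m\in\K_m$ is the class of groups $G$ with $K(m)_*\Phi^GX\neq0$, and similarly for $Y$. The ideal $L_{[m]}$ contains $\Phi Y\otimes T_m$, so by Theorem~\ref{thm:layer} it contains $\Phi X\otimes T_m$. Thus $X\otimes T_m\in L$. By (C1), both $X\otimes L_n^f\Sph$ and the fiber of $X\to X\otimes L_n^f\Sph$ lie in $L$. So $X\in L$, and (N1) finishes the proof.
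\end{proof}

\begin{thm}[Theorem~\ref{intro2}]\label{thm:primes}
Let $\U$ be a multiplicative family of nilpotent groups and $n<\infty$. Every prime ideal of compact objects of $\Sp_\U$ of height $n$ at $p$ is of the form $P(\Gamma,p,n)$. Two pro-$\U$ groups give the same prime if and only if they have the same age.
\end{thm}
\begin{proof}
Let $P$ be a prime of height $n$ at $p$, and let $I=\Loc(P)_{[n]}$. Since $\Cn_n\subseteq P$, it follows from (C1) and (N1) that a compact $X$ lies in $P$ if and only if $X\otimes L_n^f\Sph\in\Loc(P)$. As $F_n\notin P$, we get
\[X\in P\iff X\otimes F_n\in P\iff\Phi X\otimes T_n\in I.\]
So $I$ is proper, and it determines $P$.

By (N2), for each $Z\in\K_n$ the global spectrum corresponding to $Z\oplus\Sigma Z$ has the form $X\otimes L_n^f\Sph$ with $X$ compact. Then $Z\in I$ if and only if $X\in P$. Since $\Phi$ is symmetric monoidal, it follows that $I$ is prime. For $P=P(\Gamma,p,n)$ we get $I=\{Z\mid K(n)_*Z(\Gamma)=0\}$. Both claims now follow from Proposition~\ref{prop:primes}.
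\end{proof}

Rationally we can also describe the topology. We topologize the set of ages as a subspace of the product of copies of $\{0,1\}$ indexed by the isomorphism classes in $\U$.

\begin{thm}\label{thm:rational}
Let $\U$ be a family of nilpotent groups.
\begin{enumerate}[i)]
\item The Balmer spectrum of $\K_0(\U)$ with the constructible topology is homeomorphic to the space of ages.
\item We have $I_\aaa\subseteq I_\bbb$ if and only if $\bbb\subseteq\aaa$, and $\aaa$ and $\bbb$ contain the same $\ell$-groups for each $\ell\notin\Pi(\aaa)$.
\item Call a set $S$ of ages \emph{admissible} if it is open and closed, and if $\bbb\in S$ and $I_\aaa\subseteq I_\bbb$ imply $\aaa\in S$. The thick ideals of $\K_0(\U)$ correspond bijectively to the unions of admissible sets.
\end{enumerate}
\end{thm}
\begin{proof}
For i), the bijection of Proposition~\ref{prop:primes} is continuous, because each condition $\eb_G\in I$ is constructible. Its source is compact and its target is Hausdorff.

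For ii), assume first the stated condition, and let $X\in I_\aaa$. Take $Q$ as in case a). The Sylow subgroups of $Q$ lie in $\bbb$, and hence so does $Q$. Since $X\otimes e_Q\in N_\aaa\subseteq I_\bbb$ and $I_\bbb$ is prime, we get $X\in I_\bbb$.

Conversely, $I_\aaa\subseteq I_\bbb$ clearly implies $\bbb\subseteq\aaa$. Suppose that $\ell\notin\Pi(\aaa)$ and that some $\ell$-group lies in $\aaa$ but not in $\bbb$. Let $\V$ be a family of $\ell$-groups of bounded class and exponent, as in the proof of Proposition~\ref{prop:dichotomy}, which contains this group. Then $\aaa\cap\V$ and $\bbb\cap\V$ are finite up to isomorphism, and they have largest elements $Q_\aaa\not\cong Q_\bbb$.

Start with $\eb_{Q_\bbb}$, and run through the groups $H\in\aaa\cap\V$ of order greater than $|Q_\bbb|$ in order of increasing size. At each step the homology at $H$ is a finite-dimensional graded representation $M$ of $\Out(H)$. We kill it by coning off a map from the graded projective functor $M\otimes_{\Out(H)}\eb_H$. This does not change the values at other groups of order at most $|H|$. We end with an object $Z$, built from groups in $\V$, such that $Z(Q_\bbb)\neq0$ and $Z(Q_\aaa)=0$. The value of $Z$ at any group agrees with its value at the largest quotient in $\V$. Hence $Z\in I_\aaa$ and $Z\notin I_\bbb$, a contradiction.

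For iii), Theorem~\ref{thm:layer} gives $X\in\langle X\otimes X\rangle$, so all ideals are radical. By Balmer's classification \cite[Theorem~4.10]{Balmer} they correspond to the unions of closed sets with quasi-compact complement. In a spectral space these closed sets are the constructible sets that are closed under specialization. By i) they are the admissible sets.
\end{proof}

\begin{ex}
Let $\U$ be the family of all finite $\ell$-groups. The rational primes of non-isomorphic finitely generated pro-$\ell$ groups are incomparable. The prime of an infinitely generated pro-$\ell$ group is contained in the primes of all its quotients. The free pro-$\ell$ group of infinite rank gives the zero ideal.
\end{ex}

Proposition~\ref{prop:key} also has an unstable consequence. For an orthogonal space $A$, write $A^H$ for the $H$-fixed points of its underlying $H$-space.

\begin{coro}
Let $f\colon A\to B$ be a morphism between orthogonal spaces built from finitely many cells $L_{G,V}\times D^l$, where each $G$ is an $\ell$-group of order at most $k$ and $V$ is faithful. Let $H$ be an $\ell$-group with $d_\ell(H)\geqslant2k$, and let $n<\infty$. If $f^H$ is a $K(n)$-equivalence, then so is $f^{H'}$ for every quotient $H'$ of $H$.
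\end{coro}
\begin{proof}
Work with the family of all $\ell$-groups, and let $\aaa$ be the class of quotients of $H$. Put $X=\Phi(\cone(\Sigma^\infty_+f))\otimes T_n$, so that $X(H)=0$. By \eqref{eq:orbits}, \eqref{eq:image} and \eqref{eq:truncate}, the cells of $X_\aaa$ lie in $\aaa$ and have order at most $k$. Suppose that $X_\aaa\neq0$. Apply Lemma~\ref{lem:surj} and Proposition~\ref{prop:key} to a cell of maximal order and all its central subgroups of order $\ell$. This gives $X_\aaa(H)\neq0$, a contradiction. So $X$ vanishes on $\aaa$.
\end{proof}

\section{Families containing a non-nilpotent group}\label{sec:wild}

In this section $\U$ is a multiplicative family which contains a non-nilpotent group. We work rationally, and view $\K_0$ as the category of perfect complexes of functors on $h\E^\op$. Its unit is the constant functor $\QQ$.

Let $R$ be a non-nilpotent group of least order in $\U$. All its proper subgroups and proper quotients are nilpotent. By Schmidt's theorem \cite[III.5.2]{Huppert} it has the form
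\[R=M\rtimes\FF_q,\]
where $q$ is a prime and $M$ is a non-trivial irreducible representation of the additive group $\FF_q$ over the field $\FF_\ell$, for a prime $\ell\neq q$. In particular, $M$ is its own centralizer in $R$.

\subsection{Definable sets}

\begin{defi}
A \emph{definable set} is a functor $D\colon h\E^\op\to\mathrm{Set}$ which is a finite disjoint union of functors $h\E(-,G)/\Lambda$ with $\Lambda\leqslant\Out(G)$. A subfunctor is \emph{complemented} if its complement is also a subfunctor.
\end{defi}

The linearization $\QQ[D]$ of a definable set is a finitely generated projective functor. A complemented subfunctor of $D$ is a union of components, so it is definable. By the Yoneda lemma, the quotient of $D$ by a finite group of automorphisms is definable. Sorting pairs of surjections by their image, as in \eqref{eq:image}, then shows that definable sets are closed under finite products.

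All inflation maps of a definable set are injective. So diagonals and graphs are complemented, and definable sets are closed under fiber products. Evaluation at a pro-$\U$ group commutes with all these constructions.

\begin{lemm}\label{lem:definable}
Let $I$ be an ideal of $\K_0$, and let $D'\to D$ and $E\to D$ be maps of definable sets.
\begin{enumerate}[i)]
\item If $\QQ[D]\in I$, then $\QQ[D']\in I$.
\item If the cone of $\QQ[E]\to\QQ[D]$ lies in $I$, then so does the cone of $\QQ[E\times_DD']\to\QQ[D']$.
\end{enumerate}
\end{lemm}
\begin{proof}
The graph of $D'\to D$ is complemented in $D\times D'$. So $\QQ[D']$ is a summand of $\QQ[D]\otimes\QQ[D']$. Likewise, the second map in ii) is a summand of the first map tensored with $\QQ[D']$.
\end{proof}

A \emph{marker} of a group $H$ is a normal subgroup $N$ with $H/N\cong R$. The markers form the definable set $h\E(-,R)/\Out(R)$. A marker $N$ determines the line $\Hom(H/N,\FF_q)$ in $\Hom(H,\FF_q)$. A \emph{circuit} is a minimal set of markers whose lines are linearly dependent. Inflation preserves and reflects linear dependence. So the circuits with $r$ elements form a definable set $\Circ_r$, a complemented subfunctor of the $r$th symmetric power of the set of markers.

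\begin{lemm}\label{lem:realize}
Let $L$ be an $\FF_q$-vector space spanned by non-zero, pairwise linearly independent vectors $\chi_\omega$ for $\omega\in\Omega$. Then there is a pro-$\U$ group $\Gamma$, finite if $\Omega$ is finite, with $\Hom(\Gamma,\FF_q)=L$. Its markers correspond bijectively to the elements $\omega\in\Omega$, and the line of $\omega$ is spanned by $\chi_\omega$.
\end{lemm}
\begin{proof}
Let $\Gamma=M^\Omega\rtimes\Hom(L,\FF_q)$, where $\lambda$ acts on the factor $M_\omega$ through $\lambda(\chi_\omega)$. This is the limit of the corresponding groups for the finite subsets of $\Omega$, so we may assume that $\Omega$ is finite. Each $\omega$ gives a surjection $\Gamma\to R$ with kernel $N_\omega$. Together they embed $\Gamma$ in $R^\Omega$, so $\Gamma\in\U$. The commutator subgroup of $\Gamma$ is $M^\Omega$, so $\Hom(\Gamma,\FF_q)=L$, and $\chi_\omega$ spans the line of $N_\omega$.

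Let $\beta\colon\Gamma\to R$ be any surjection. It maps the Sylow subgroup $M^\Omega$ onto $M$, so it maps some factor $M_\omega$ isomorphically onto $M$. For any such $\omega$, the group $\beta^{-1}(M)$ is the centralizer $M^\Omega\rtimes\chi_\omega^\perp$ of $M_\omega$. These centralizers are distinct, so $\omega$ is unique and $\beta$ kills the other factors. It also kills $\chi_\omega^\perp$, which is a $q$-group mapping into $M$. Hence $\ker\beta=N_\omega$.
\end{proof}

Consider a first order language with equality and finitely many function symbols $f$, of arities $j_f\geqslant0$. We assume that it has at least one constant and no relation symbols.

\begin{prop}\label{prop:code}
There are definable sets $D$ and $D_f$, and maps $D_f\to D^{j_f+1}$, with the following property. For every structure $A$ in the language there is a pro-$\U$ group $\Gamma$, finite if $A$ is finite, such that $D(\Gamma)\cong A$ and each $D_f(\Gamma)\to A^{j_f+1}$ is a bijection onto the graph of $f$.
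\end{prop}
\begin{proof}
For $1\leqslant i\leqslant\max_fj_f+1$ choose disjoint sets $B_i$ with $|B_i|=2^{i-1}$, and let $B$ be their union. For a sufficiently large integer $N$, choose distinct integers $r_0$ and $r_f$ in the interval $[N+|B|,2N)$. Put $D=\Circ_{r_0}$. Let
\[D_f\subseteq\Circ_{r_f}\times D^{j_f+1}\]
consist of the tuples $(S,S_1,\dots,S_{j_f+1})$ such that, for each $i$, the binary expansion of $|S\cap S_i|$ contains the term $2^{i-1}$. This is a complemented subfunctor.

Given $A$, we build a set $\Omega\supseteq A\times B$ with some distinguished subsets. For $a\in A$, let $S_a$ consist of $\{a\}\times B$ and enough new points to make $|S_a|=r_0$. For each $f$ and each tuple $w=(a_1,\dots,a_{j_f+1})$ in its graph, let $S_w$ consist of $\bigcup_i\{a_i\}\times B_i$ and enough new points to make $|S_w|=r_f$. Each distinguished set has at least $N$ points that lie in no other distinguished set.

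Let $L$ be the vector space with generators $\chi_\omega$ for $\omega\in\Omega$, and one relation $\sum_{\omega\in S}\chi_\omega=0$ for each distinguished set $S$. A linear combination of these relations with two or more non-zero coefficients involves at least $2N$ generators. So the $\chi_\omega$ are non-zero and pairwise independent, and the circuits with fewer than $2N$ elements are exactly the distinguished sets.

Take $\Gamma$ as in Lemma~\ref{lem:realize}. Then $D(\Gamma)=\{S_a\}$ and $\Circ_{r_f}(\Gamma)=\{S_w\mid w\text{ in the graph of }f\}$. Finally, $|S_w\cap S_a|$ is the sum of $2^{i-1}$ over those $i$ with $a_i=a$. This identifies $D_f(\Gamma)$ with the graph of $f$.
\end{proof}

\subsection{Global spectra associated to sentences}

\begin{constr}
Let $\psi=\forall x_1\dots\forall x_k\,\theta$ be a sentence with $\theta$ quantifier-free. We call the first $j_f$ coordinates of $D_f\to D^{j_f+1}$ the \emph{inputs}, and the last one the \emph{output}.

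Let $\mathcal T$ be a finite set of terms closed under subterms. An \emph{evaluation} of $\mathcal T$ assigns an element of $D$ to each variable in $\mathcal T$, and an element of $D_f$ to each term $f(t_1,\dots,t_{j_f})\in\mathcal T$. The \emph{value} of a variable is its assigned element, and the value of any other term is its output. We require that the inputs of $f(t_1,\dots,t_{j_f})$ be the values of the $t_i$. The evaluations form a definable set $D^{\mathcal T}$, since it is an iterated fiber product.

Let $V_\theta$ be the set of evaluations of the terms in $\theta$ under which $\theta$ is false. Let $V_f$ be the set of pairs of distinct elements of $D_f$ with the same inputs. Both are complemented in definable sets. Define
\[Y_\psi=\QQ[V_\theta]\oplus\bigoplus_f\Big(\QQ[V_f]\oplus\cone\big(\QQ[D_f]\to\QQ[D^{j_f}]\big)\Big)\in\K_0.\]
For a pro-$\U$ group $\Gamma$, we have $Y_\psi(\Gamma)=0$ if and only if each $D_f(\Gamma)\to D(\Gamma)^{j_f}$ is a bijection and the resulting structure on $D(\Gamma)$ is a model of $\psi$.
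\end{constr}

\begin{prop}\label{prop:logic}
\leavevmode
\begin{enumerate}[i)]
\item $Y_\psi$ vanishes at some group in $\U$ if and only if $\psi$ has a finite model.
\item $\langle Y_\psi\rangle$ is a proper ideal if and only if $\psi$ has a model. In that case $Y_\psi$ vanishes at some pro-$\U$ group.
\end{enumerate}
\end{prop}
\begin{proof}
Part i) follows from the construction and Proposition~\ref{prop:code}. If $\psi$ has a model, the same proposition gives a $\Gamma$ with $Y_\psi(\Gamma)=0$, so the ideal is proper.

Assume that $\psi$ has no model. By Herbrand's theorem there is a finite set $\mathcal T$ of closed terms, closed under subterms, such that every equivalence relation on $\mathcal T$ has one of two defects. Either it separates two terms $f(t_1,\dots,t_{j_f})$ and $f(t_1',\dots,t_{j_f}')$ in $\mathcal T$ whose arguments it identifies, or it makes false an instance of $\theta$ whose terms all lie in $\mathcal T$.

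Decompose $D^{\mathcal T}$ according to which terms have equal values. Each piece then maps to some $V_f$ or to $V_\theta$. By Lemma~\ref{lem:definable}~i), $\QQ[D^{\mathcal T}]\in\langle Y_\psi\rangle$. Adding one term at a time, we see that the map from $D^{\mathcal T}$ to the point is a composite of base changes of the maps $D_f\to D^{j_f}$. By Lemma~\ref{lem:definable}~ii) the cone of $\QQ[D^{\mathcal T}]\to\QQ$ also lies in $\langle Y_\psi\rangle$. Hence $\QQ\in\langle Y_\psi\rangle$.
\end{proof}

\begin{ex}\label{ex:successor}
Let $\psi$ say that a unary function is injective and that a given constant is not in its image. This sentence has only infinite models. So $Y_\psi$ is non-zero at every group in $\U$, but it vanishes at some pro-$\U$ group and does not generate the unit ideal.
\end{ex}

An object of $\K_0$ is given by finite data: finitely many groups, and matrices of idempotents and differentials whose entries are rational linear combinations of surjections. This is the input for the algorithms in the next theorem. The object $Y_\psi$ can be computed from $\psi$.

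\begin{thm}[Theorem~\ref{intro3}]\label{thm:wild}
Let $\U$ be a multiplicative family containing a non-nilpotent group.
\begin{enumerate}[i)]
\item There is $Y\in\K_0(\U)$ such that $\langle Y\rangle$ is proper and $Y(\Gamma)\neq0$ for every pro-$\U$ group $\Gamma$.
\item It is undecidable whether a given object of $\K_0(\U)$ generates the unit ideal, and whether it vanishes at some group in $\U$.
\end{enumerate}
\end{thm}
\begin{proof}
By the theorems of Church, Turing and Trakhtenbrot, it is undecidable whether a first order sentence has a model, and whether it has a finite model \cite[Chapter~2]{BGG}. Introducing Skolem functions and replacing relations by functions, we see that the same holds for sentences of the form considered above. So ii) follows from Proposition~\ref{prop:logic}.

For i), take such a sentence $\psi$. Add a new constant $o$ and a new unary function $s$ to the language, and let $\psi'$ say that $\psi$ holds and that $s$ is injective. Let $E\subseteq D_s\times D_o$ consist of the pairs in which the input of the first entry differs from the output of the second. Define
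\[Z_\psi=Y_{\psi'}\oplus\big(\QQ[E]\to\QQ[D]\to\QQ\big).\]
The first differential is the output minus the input of the $D_s$-entry, and the second is the augmentation.

Suppose that $Z_\psi(\Gamma)=0$ for a pro-$\U$ group $\Gamma$. Then $A=D(\Gamma)$ is a model of $\psi'$, and the graph on $A$ with edges $x\to s(x)$ for $x\neq o$ is connected. Since $s$ is injective, the graph with all the edges $x\to s(x)$ is a finite cycle or an infinite path. It stays connected when one edge is removed, so it is a finite cycle. Hence $\psi$ has a finite model. Conversely, given a finite model of $\psi$, let $s$ be a cyclic permutation of it. Proposition~\ref{prop:code} then gives a group in $\U$ at which $Z_\psi$ vanishes.

Assume that i) is false. Then $\QQ\in\langle Z_\psi\rangle$ if and only if $\psi$ has no finite model. We claim that the set of $\psi$ with $\QQ\in\langle Z_\psi\rangle$ is recursively enumerable.

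There are exact tensor functors in both directions between $\K_0(\U)$ and $\K_0(\Fin)$. One is restriction, and the other is precomposition with the functor that sends a group to its largest quotient in $\U$. Both preserve $Z_\psi$, so we may assume that $\U=\Fin$. Then $\QQ\in\langle Z_\psi\rangle$ holds exactly when $\QQ$ is obtained from objects $Z_\psi\otimes e_G$ by finitely many shifts, cones and retracts up to homotopy. Such a construction is a finite list of groups and rational matrices, and it can be checked mechanically. This proves the claim.

The sentences that do have a finite model are also recursively enumerable. So the existence of a finite model would be decidable, contradicting Trakhtenbrot's theorem.
\end{proof}

\begin{rem}
For $Y$ as in i), the primes containing $Y$ form a non-empty set which is open in the constructible topology. So the primes of pro-$\U$ groups are not even dense in that topology. By contrast, membership in thick ideals of $\K_0$ is decidable for the family of all nilpotent groups, or of all $\ell$-groups. Indeed, by Theorem~\ref{thm:layer} either answer has a finite witness.
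\end{rem}

\begin{coro}\label{cor:lie}
In the global stable homotopy category for all compact Lie groups there is a compact object $Y'$ which generates a proper thick ideal, although $K(n)_*\Phi^GY'\neq0$ for every compact Lie group $G$, every prime $p$ and all $0\leqslant n\leqslant\infty$.
\end{coro}
\begin{proof}
The localizing subcategory generated by the $b_H$ with $H$ finite is equivalent to $\Sp_{\Fin}$ by \cite[Theorem~4.5.1]{Schwede}. Take $Y_\psi$ as in Example~\ref{ex:successor}, for $\U=\Fin$. By (N2) there are finite groups $H_1,\dots,H_r$ and an object $Y\in\thick(b_{H_1},\dots,b_{H_r})$ whose rationalization corresponds to $Y_\psi\oplus\Sigma Y_\psi$. Let $m$ be the product of the orders of the $H_i$, and put $Y'=Y\oplus\Sph/m$. For some profinite group $\Gamma$ the spectrum $\Phi^\Gamma Y'$ is rationally trivial, so $Y'$ generates a proper thick ideal.

Let $G$ be a compact Lie group. We have $\Phi^Gb_{H_i}\simeq\Sigma^\infty_+(\Hom(G,H_i)\orb H_i)$. So inflation gives $\Phi^GY\simeq\Phi^{\pi_0G}Y$, and this spectrum is rationally non-trivial. If $p$ does not divide $m$, it is also $p$-locally finite, so all its Morava $K$-theories at $p$ are non-zero. If $p$ divides $m$, then $K(n)_*(\Sph/m)\neq0$ for all $n\geqslant1$.
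\end{proof}

\appendix

\section{Global spectra at a single height}\label{app}

We prove Proposition~\ref{prop:compare}. The argument is the usual splitting of equivariant spectra by Tate vanishing.

By a theorem of Linskens, Nardin and Pol \cite{LNP}, $\Sp_\U$ is the partially lax limit of the symmetric monoidal $\infty$-categories $\Sp^G$ of genuine $G$-spectra. That is, a global spectrum $X$ consists of $G$-spectra $X_G$ and coherent maps $\alpha^*X_G\to X_H$ for homomorphisms $\alpha\colon H\to G$, which are equivalences when $\alpha$ is injective. Global spaces have the same description, compatibly with $\Sigma^\infty_+$.

For a surjection $\alpha\colon H\to G$ and a $G$-space $A$ we have $(\alpha^*A)^H=A^G$. The category $\Sp^G$ is obtained from based $G$-spaces by inverting the representation spheres \cite[Appendix~C]{GM}. So these identities extend to coherent equivalences $\Phi^H\alpha^*\simeq\Phi^G$ of symmetric monoidal left adjoints. Restricting the lax limit to $\E$ and applying the functors $\Phi^G$ defines $\Phi$. It is symmetric monoidal and preserves colimits. For a global space $A$, the functor $\Phi\Sigma^\infty_+A$ is the suspension spectrum of the restriction of $A$ to $\E$. In particular $\Phi b_G\simeq\Sigma^\infty_+(\Hom(-,G)\orb G)$.

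Let $\Pp$ be the family of proper subgroups of $G$, and let $q_G$ be the cofiber of the map $\Sigma^\infty_+(E\Pp\orb G)\to b_G$ induced on global quotients by $E\Pp\to\ast$. On $\E$, this map is the inclusion of the non-surjective homomorphisms, so $\Phi q_G\simeq e_G$. By induction on the order of $G$, the $q_G$ generate $\Sp_\U$ as a localizing subcategory. Moreover
\[\map(q_G,X)\simeq\map_G(\widetilde E\Pp,X_G).\]
Under this equivalence, the map to $\map(e_G,\Phi X)\simeq\Phi^GX_G$ induced by $\Phi$ is the one given by taking geometric fixed points. Indeed, both maps are natural in $X$, and both send the identity of $q_G$ to the class of the identity homomorphism.

\begin{lemm}\label{lem:tate}
Let $X$ be a $G$-spectrum which is a module over $L_n^f\Sph$, let $F$ be a finite spectrum of type $n$, and put $X'=X\otimes F$. Then $\map_G(\widetilde E\Pp,X')\to\Phi^GX'$ is an equivalence.
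\end{lemm}
\begin{proof}
The fiber of this map is $\map_G(\widetilde E\Pp,E\Pp_+\otimes X')$. By isotropy separation \cite[Chapter~V]{LMS}, the $G$-spectrum $E\Pp_+\otimes X'$ has a finite filtration with one layer $Z$ for each conjugacy class of proper subgroups $H$. Write $W=N_GH/H$. The layer $Z$ is the image of the free $W$-spectrum $EW_+\otimes\Phi^HX'$ under the right adjoint of $\Phi^H\colon\Sp^G\to\Sp^W$. By (C3), applied to all subgroups of $W$, this free $W$-spectrum is also cofree. Hence
\[\map_G(\widetilde E\Pp,Z)\simeq\map(\Phi^H\widetilde E\Pp,\Phi^HX')^{hW}=0.\qedhere\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:compare}]
It remains to prove the last sentence of the proposition. Let $X$ be a global spectrum which is a module over $L_n^f\Sph$. Lemma~\ref{lem:tate}, applied with the dual of $F_n$, shows that
\[\map(q_G\otimes T_n,X)\to\map(e_G\otimes T_n,\Phi X)\]
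is an equivalence. The objects $q_G\otimes T_n$ generate $\Loc(b_G\otimes T_n\mid G\in\U)$, and $\Phi$ preserves colimits. So $\Phi$ is fully faithful on this subcategory, with essential image $\Loc(e_G\otimes T_n\mid G\in\U)$. The objects $b_G\otimes T_n$ and $e_G\otimes T_n$ are compact generators of the two categories, so the thick subcategories that they generate also correspond.
\end{proof}

\end{document}
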